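\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\cA{{\mathcal A}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cZ{{\mathcal Z}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Ga{{\mathbb G}_a}

\begin{document}

\title{On the number of primitive divisors in elliptic divisibility sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a rational point of infinite order on an elliptic curve
over $\Q$. We show that infinitely many terms of the associated
divisibility sequence have at least two primitive prime divisors.
In fact, for all but $O(x^{5/6})$ primes $p\le x$ there is a second
prime modulo which $P$ has the same order as modulo $p$. This gives,
for every curve and every such point, an elliptic counterpart of a
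theorem of A.~Schinzel of 1962.
\end{abstract}

\section{Main Results}

Let $E$ be the elliptic curve
$$
Y^2=f(X),\qquad f(X)=X^3+aX+b,\qquad a,b\in\Z,
$$
and let $P\in E(\Q)$ have infinite order. The denominator of the
abscissa of $nP$ is the square of a positive integer $D_n$, and
$(D_n)_{n\ge1}$ is called an elliptic divisibility sequence. A prime
is a \emph{primitive divisor} of $D_n$ if it divides $D_n$ and no
earlier term. The prime factors of these sequences have a large
literature (see~\cite{EE,EMW,EMS,Sil1,Str}). The basic result, due to
Silverman~\cite{Sil1}, is the analogue of Zsigmondy's theorem: every
sufficiently late term has a primitive divisor.

For the classical sequences one can go a step further.
Schinzel~\cite{Sch1,Sch2} proved that infinitely many of the numbers
$u^n-v^n$, for coprime integers $u>v\ge1$, have \emph{two} primitive
divisors, and he extended this to Lehmer numbers. His proof rests on
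Aurifeuillian factorizations. For elliptic divisibility sequences the
same conclusion seems to be known only when an isogeny or complex
multiplication supplies a factorization of the terms.

We settle the question for every $E$ and $P$. Each prime $p$ is a
primitive divisor of exactly one term, whose index we call $r_p$.
Apart from finitely many primes, $r_p$ is the order of $P$ modulo
$p$. We say that $p$ is \emph{solitary} if it is the only primitive
divisor of $D_{r_p}$.

\begin{thm}
\label{thm:count}
There are $O(x^{5/6})$ solitary primes $p\le x$. Consequently,
infinitely many terms $D_n$ have at least two primitive divisors.
More precisely, there is a constant $C$ such that for every large $y$
this happens for some $n$ with $y<n\le Cy^3$.
\end{thm}

Our second theorem applies to each term separately. Let $e_p$ be the
exponent of $p$ in $D_{r_p}$, and let
$$
\Phi_n=\prod_{p\,:\,r_p=n}p^{e_p}
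$$
be the primitive part of $D_n$. We write $\omega(k)$ for the number
of primes dividing $k$, and $P^+(k)$ for the largest of them.

\begin{thm}
\label{thm:each}
If $E$ has no complex multiplication, then for all sufficiently large $n$,
$$
\omega(\Phi_n)\gg\frac{\log n}{\log\left(4P^+(\Phi_n)/n\right)}.
$$
In particular, there is a constant $c>0$ such that no sufficiently
large prime $p$ with $r_p>p^{1-c}$ is solitary.
\end{thm}

A change of Weierstrass equation affects $D_n$ at finitely many
primes only, so both theorems hold for any equation with integer
coefficients.

After fixing notation in Section~\ref{sec:notation}, we describe in
Section~\ref{sec:motiv} the earlier work and the obstacle that has to
be overcome. Section~\ref{sec:tools} contains a zero estimate and a
determinant inequality common to both proofs. The proofs themselves
occupy Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

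\section{Notation}
\label{sec:notation}

All constants, including those in the symbols $O$, $\ll$ and $\gg$
and in the words ``sufficiently large'', may depend on $E$ and $P$
unless they are called absolute. The letters $p$ and $\ell$ stand
for primes, and $v_p$ is the $p$-adic valuation.

We denote the origin of $E$ by $O$ and the abscissa of a point
$Z\ne O$ by $X(Z)$. The absolute logarithmic Weil height is $h$. The
canonical height $\hat h$ is normalized so that
\begin{equation}
\label{eq:height}
\hat h(Z)=h(X(Z))+O(1)
\end{equation}
uniformly for all algebraic points $Z\ne O$. It is a quadratic form,
and it does not change when a torsion point is added to $Z$. For a
place $w$ of a number field $\Bbbk$, the absolute value $|\cdot|_w$
extends the usual one on $\Q$, and
$\theta_w=[\Bbbk_w:\Q_w]/[\Bbbk:\Q]$.

We call $p$ \emph{good} if $p\ge7$ and $p\nmid 4a^3+27b^2$. For such
$p$ we put $d_p=\#E(\F_p)/r_p$. Hasse's theorem gives
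\begin{equation}
\label{eq:hasse}
|p-d_pr_p|\le 3p^{1/2}\qquad\text{and}\qquad d_pr_p\le2p.
\end{equation}
Let $w$ lie above a good prime $p$, and let $T\ge1$. Two points of
$E(\Bbbk_w)$ are \emph{congruent modulo $p^T$} if they have the same
image in the group $E({\mathcal O}_w/p^T{\mathcal O}_w)$, where
${\mathcal O}_w$ is the ring of integers of $\Bbbk_w$. Thus
$r_pP\equiv O\pmod{p^{e_p}}$. If $Z\equiv Z'\pmod{p^T}$ and $Z$ does
not reduce to $O$ in the residue field of $w$, then $X(Z)$ and
$X(Z')$ lie in ${\mathcal O}_w$ and are congruent modulo $p^T$. We
refer to~\cite{Sil2} for the standard facts about elliptic curves.

\section{Motivation}
\label{sec:motiv}

Two algebraic mechanisms are known to produce additional prime
factors of $D_n$.

\begin{description}
\item[A.] If $P$ is the image of a rational point under an isogeny of
degree greater than one, then the sequence of that point essentially
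divides $(D_n)$. Everest, Miller and Stephens~\cite{EMS} deduced that
only finitely many terms are prime in this case. Eisentr\"ager and
Everest~\cite{EE} used such a descent to obtain terms with two
primitive divisors, with an application to Hilbert's tenth problem.

\item[B.] If $E$ has complex multiplication, then the sequence can be
indexed by ideals of the endomorphism ring. Streng~\cite{Str} proved
a primitive divisor theorem in this setting. It yields several
primitive divisors of $D_n$ when $n$ is large and has prime factors
which split in that ring.
\end{description}

For a general curve and point, neither {\bf A} nor {\bf B} is
available, and no algebraic factorization of $\Phi_n$ is known. One
may instead start from a prime $p$ and take $n=r_p$. Since
$\log\Phi_n$ has order $n^2$, the number $\Phi_n$ is much larger than
$p$ for most $p$, and hence composite. It could, however, be a power
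of $p$. Pomerance~\cite{Pom} argues in this way for the numbers
$2^n-1$, and appeals to the $abc$ conjecture to exclude prime powers.

The problem is therefore to improve on the trivial estimate
\begin{equation}
\label{eq:trivial}
e_p\log p\ll r_p^2,
\end{equation}
which is sharp at every large solitary prime. We know of no bound for
linear forms in $p$-adic elliptic logarithms that does so.

For the multiplicative group there are two kinds of improvement.
Jaswal~\cite{Jas}, following a method that he credits to Matsusaka
and Bachmann, has recently shown that $v_p(u^{p-1}-1)$ is
$O(p^{1/2}\log u)$ on average over $p$. He constructs one
interpolation determinant on which each prime $p$ acts by a shift of
the exponent. This depends on the period $p-1$ being a linear function
of $p$, which $r_p$ is not. In proving Theorem~\ref{thm:count} we
adopt his principle, but use the shifts $(r_p,p)$ of a
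two-dimensional array. Once $d_p$ is fixed, \eqref{eq:hasse} confines
these shifts to a narrow strip.

For a single prime, Yamada~\cite{Yam} and Stewart~\cite{St2} improved
the trivial bound by introducing auxiliary numbers of small height.
The proof of Theorem~\ref{thm:each} uses an auxiliary point for the
same purpose. It also uses translation by a finite subgroup, an idea
from Bombieri's equivariant form of the Thue--Siegel
principle~\cite{Bom}. Lower bounds for the number of primitive
divisors in terms of the largest one go back, for Lucas and Lehmer
numbers, to Stewart~\cite{St1}.

We expect that almost all terms $D_n$ have two primitive divisors. We
do not prove this, since Theorem~\ref{thm:count} concerns almost all
primes, and not almost all indices.

\section{Main Tools}
\label{sec:tools}

The first lemma is contained in Silverman's proof of the primitive
divisor theorem~\cite{Sil1}. We recall the argument.

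\begin{lem}
\label{lem:prim}
For all sufficiently large $n$, we have $n^2\ll\log\Phi_n\ll n^2$.
\end{lem}

\begin{proof}
By~\eqref{eq:height}, $\log D_n\le \hat h(P)n^2/2+O(1)$, which gives
the upper bound. By Siegel's theorem,
$\log D_n=(\hat h(P)/2+o(1))n^2$.

A prime $p$ divides $D_n$ if and only if $r_p\mid n$. In that case
the theory of the formal group gives $v_p(D_n)=e_p+v_p(n/r_p)$, up to
a bounded error when $p=2$. If also $r_p<n$, then
$p^{e_p}\mid D_{n/\ell}$ for some $\ell\mid n$. Hence
$$
D_n\ll n\,\Phi_n\prod_{\ell\mid n}D_{n/\ell},
$$
and the lower bound follows because $\sum_\ell\ell^{-2}<1/2$.
\end{proof}

Let $\cZ\subset\C^2$. We say that $F\in\C[z_1,z_2]$ \emph{vanishes to
order $k$ on $\cZ$} if $(z_2-\beta)^k$ divides $F(\alpha,z_2)$ for
every $(\alpha,\beta)\in\cZ$. Only derivatives in the second variable
are involved.

Let $G=E\times G_2$, where $G_2$ is either the additive group $\Ga$
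or $E$. The \emph{coordinates} of a point $(Z_1,Z_2)\in G(\C)$ are
$(X(Z_1),Z_2)$ in the first case and $(X(Z_1),X(Z_2))$ in the second.
The next statement is Philippon's zero
estimate~\cite[Th\'eor\`eme~2.1]{Phi} for the group $G$ and the
analytic subgroup $\{O\}\times G_2$.

\begin{lem}
\label{lem:zero}
There is an absolute constant $c_0\ge1$ with the following property.
Let $K,L,T$ be positive integers. Let $\Sigma\subset G(\C)$ be a
finite nonempty set such that the points of $\Sigma+\Sigma$ have
finite coordinates, and let $\cZ$ be the set of these coordinates.
Suppose that a nonzero polynomial, of degree at most $L$ in $z_1$ and
at most $K$ in $z_2$, vanishes to order $2T+1$ on $\cZ$. Then there
is a connected algebraic subgroup $H\ne G$ with
\begin{equation}
\label{eq:zero}
T^{\rho(H)}\cdot\#\bigl((\Sigma+H)/H\bigr)\cdot\delta(H)\le c_0KL.
\end{equation}
Here $\rho(H)=0$ if $H=\{O\}\times G_2$, and $\rho(H)=1$ otherwise.
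If $H$ is trivial then $\delta(H)=1$. If $H$ is a curve then
$\delta(H)=L\delta_1+K\delta_2$, where $\delta_i$ is the degree of the
projection of $H$ to the $i$th factor, a constant map having degree zero.
\end{lem}

In~\cite{Phi} the set $\Sigma$ contains the origin. To reduce to that
case, choose $\sigma\in\Sigma$, replace $\Sigma$ by $\Sigma-\sigma$,
and compose the projective embedding of $G$ with translation by
$2\sigma$. None of the degrees changes.

When no such polynomial exists, we use an interpolation determinant
in the sense of Laurent~\cite{Lau}. As in~\cite{Jas}, many primes may
contribute to the same determinant.

\begin{lem}
\label{lem:det}
Let $K,L,T$ be positive integers and let $\Bbbk$ be a number field.
Let $\cZ\subset\Bbbk^2$ be a finite set whose points $(\alpha,\beta)$
satisfy $h(\alpha)\le h_1$ and $h(\beta)\le h_2$. Suppose that no
nonzero polynomial, of degree less than $L$ in $z_1$ and less than
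$K$ in $z_2$, vanishes to order $2T+1$ on $\cZ$.

Let $\cW$ be a finite set of finite places of $\Bbbk$. For each
$w\in\cW$, lying above the prime $p_w$, suppose that
$\cZ\subset{\mathcal O}_w^2$, and that $\cZ$ is a union of at most
$KL/(6T)$ classes such that
\begin{equation}
\label{eq:class}
\alpha\equiv\alpha'\pmod{p_w^T}\qquad\text{and}\qquad
\beta\equiv\beta'\pmod{p_w}
\end{equation}
in ${\mathcal O}_w$ whenever $(\alpha,\beta)$ and $(\alpha',\beta')$
are in the same class. Then
$$
T\sum_{w\in\cW}\theta_w\log p_w\le 2L(h_1+1)+2K(h_2+2).
$$
\end{lem}

\begin{proof}
For $(\alpha,\beta)\in\cZ$ and $t\ge0$, consider the row vector
$$
{\mathbf r}(\alpha,\beta,t)=
\left(\alpha^i\binom{k}{t}\beta^{k-t}\right)_{0\le i<L,\ 0\le k<K},
$$
in which the entries with $k<t$ are zero. By hypothesis, the rows
with $t\le2T$ span $\Bbbk^{KL}$. We select $KL$ of them forming a
matrix with determinant $\Delta\ne0$.

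Let $w\in\cW$ and $p=p_w$. Fix a representative in each class, and
let $(\alpha_0,\beta_0)$ represent the class of $(\alpha,\beta)$.
Taylor's formula and~\eqref{eq:class} give
$$
{\mathbf r}(\alpha,\beta,t)\equiv
\sum_{t'=t}^{t+T-1}\binom{t'}{t}(\beta-\beta_0)^{t'-t}\,
{\mathbf r}(\alpha_0,\beta_0,t')\pmod{p^T}.
$$
For $t\le 2T$ only the values $t'<3T$ occur. So our matrix equals
$M_0+p^TM_1$, where $M_0$ and $M_1$ have entries in ${\mathcal O}_w$
and $M_0$ has rank at most $3T\cdot KL/(6T)=KL/2$. Expanding the
determinant by linearity in the rows, we obtain
$$
\log|\Delta|_w\le-\tfrac12\,TKL\log p.
$$

At a finite place $w\notin\cW$, the number $|\Delta|_w$ is at most
the product, over the selected rows, of
$\max(1,|\alpha|_w)^L\max(1,|\beta|_w)^K$. At an infinite place the
same bound holds with the extra factor $(2^KKL)^{KL}$. The product
formula, divided by $KL$, now yields
$$
\frac T2\sum_{w\in\cW}\theta_w\log p_w\le Lh_1+Kh_2+K\log2+\log(KL).
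$$
It remains to note that $\log(KL)\le K+L$.
\end{proof}

The last lemma provides the auxiliary point for
Theorem~\ref{thm:each}. The idea of finding points modulo $p$ from
three values of $f$ whose product is a square is due to
Ska\l ba~\cite{Ska}. We use the identity in the form given by
Ulas~\cite{Ula}.

\begin{lem}
\label{lem:aux}
Suppose that $ab\ne0$. There is a constant $\varepsilon_0>0$ with the
following property. Let $p$ be a sufficiently large prime with
$\log(2d_p)\le\varepsilon_0\log p$. Then there are a field
$\Bbbk_0\subset\Q_p$ with $[\Bbbk_0:\Q]\le4$, a point
$Q\in E(\Bbbk_0)$ and an integer $j$, such that $P$ and $Q$ are
linearly independent over $\Z$, and
$$
Q\equiv jP\pmod p,\qquad \hat h(Q)\ll\log(2d_p).
$$
\end{lem}

\begin{proof}
Let $B=C_0d_p$, where $C_0$ is a large constant. For an integer
$t\in[1,B]$, put $u=f(t)$ and
$$
x_0=t,\qquad x_1=-\frac ba\cdot\frac{u^2+u+1}{u(u+1)},\qquad x_2=ux_1.
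$$
These are nonconstant rational functions of $t$, of degrees $1$, $6$
and $6$. We discard the $O(1)$ values of $t$ for which $u(u+1)=0$ or
$f(x_1)=0$. The relation $ax_1(u-u^3)=b(u^3-1)$ says that
$f(x_2)=u^3f(x_1)$. Therefore
$$
f(x_0)f(x_1)f(x_2)=\bigl(u^2f(x_1)\bigr)^2.
$$
The three factors on the left are nonzero rational numbers of height
$O(\log B)$. If $\varepsilon_0$ is small and $p$ is large, they are
thus $p$-adic units. They cannot all be quadratic nonresidues, so
one of them is a square in $\Q_p$.

A given rational number occurs among $x_0,x_1,x_2$ for at most $13$
values of $t$. Hence we have at least $B/13-O(1)$ points of $E(\Q_p)$
with rational abscissa and height $O(\log B)$. By the Mordell--Weil
theorem, only $(\log B)^{O(1)}$ of them lie in $E(\Q)$. So for large
$C_0$ there is a set $\cA$ of at least $B/14$ such points, each
quadratic over $\Q$ and conjugate to its negative.

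At least $C_0/14$ points of $\cA$ have their reductions in the same
coset of the subgroup generated by $P$ in $E(\F_p)$. By Northcott's
theorem, $E$ has only finitely many torsion points of degree at most
$4$. If $C_0$ is large, two of these points $Q_1,Q_2\in\cA$ therefore
have a difference $Q=Q_1-Q_2$ of infinite order. We take
$\Bbbk_0=\Q(Q_1,Q_2)$. The congruence and the height bound are clear.
Finally, the trace of $Q$ from $\Bbbk_0$ to $\Q$ is $O$. Taking the
trace of a relation $\lambda P+\mu Q=O$ gives $\lambda=0$, and then
$\mu=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}
\label{sec:proof1}

Let $\cS$ be the set of solitary primes, and let $x$ be large. It is
enough to bound the number of $p\in\cS$ with $x/2<p\le x$. All of
these primes are good. The map $p\mapsto r_p$ is injective on $\cS$,
so at most $x^{5/6}$ of them have $r_p\le x^{5/6}$.

Each of the others belongs to a set
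$$
\cP_{d,N}=\{p\in\cS\ :\ x/2<p\le x,\ N/2<r_p\le N,\ d_p=d\},
$$
where $N>x^{5/6}$ is a power of $2$ and, by~\eqref{eq:hasse},
$d\le4x/N$. We fix $d$ and $N$, put $W=Nx^{1/2}$, and show that
\begin{equation}
\label{eq:goal}
\#\cP_{d,N}\ll W^{1/2}.
\end{equation}
Note that $W^{1/2}\le N^{4/5}$.

For $p\in\cP_{d,N}$ we have $p^{e_p}=\Phi_{r_p}$. By
Lemma~\ref{lem:prim}, there is a constant $c_1>0$ such that all these
primes satisfy
$$
e_p\ge T,\qquad\text{where}\quad T=\lfloor c_1N^2/\log x\rfloor .
$$
We fix an integer $M>175c_0$ and set
$$
L=\lceil W^{1/2}\rceil,\qquad K=\lceil 174MTW/L\rceil.
$$
Then
\begin{equation}
\label{eq:KL}
174MTW\le KL\le175MTW\qquad\text{and}\qquad K\ll TW^{1/2}.
\end{equation}

Let $R$ be a torsion point of $E$ of prime order $\ell>2x$, and let
$\Bbbk=\Q(R)$. Its only role is to keep our points away from the pole
of $X$. For $k\ge1$, define the strip
$$
\Gamma(k)=\{(s,\xi)\in\Z^2\ :\ 0\le s\le kN,\ |\xi-ds|\le kx^{1/2}\}.
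$$
In $G=E\times\Ga$ we take
$$
\Sigma=\{(sP+R,\xi)\ :\ (s,\xi)\in\Gamma(M)\}.
$$
The set $\cZ$ of coordinates of $\Sigma+\Sigma$ consists of pairs
$(X(sP+2R),\xi)$ with $(s,\xi)\in\Gamma(2M)$. Here $\xi\ll x$, and
so, by~\eqref{eq:height}, we may take
\begin{equation}
\label{eq:h1h2}
h_1\ll N^2\qquad\text{and}\qquad h_2\ll\log x
\end{equation}
in Lemma~\ref{lem:det}.

We first check that~\eqref{eq:zero} fails for each of the three
proper connected algebraic subgroups of $G$. For the trivial
subgroup, it fails by~\eqref{eq:KL}, since
$$
T\,\#\Sigma\ge M^2TW>c_0KL.
$$
The points of $\Sigma$ with $\xi=ds$ show that each of the two
projections of $\Sigma$ has at least $N$ elements. Thus for
$H=\{O\}\times\Ga$ the inequality~\eqref{eq:zero} would give
$N\le c_0L\ll N^{4/5}$. For $H=E\times\{0\}$ it would give
$TN\le c_0K\ll TN^{4/5}$. Both are false for large $x$. By
Lemma~\ref{lem:zero}, the nonvanishing hypothesis of
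Lemma~\ref{lem:det} is satisfied.

Next, let $p\in\cP_{d,N}$, and let $w$ be any place of $\Bbbk$ above
$p$. No point $sP+2R$ reduces to $O$ at $w$. Indeed, otherwise
$2r_pR$ would do so too, whereas this point has order $\ell\ne p$.
Hence $\cZ\subset{\mathcal O}_w^2$.

We put two elements of $\Gamma(2M)$ in the same class if they differ
by a multiple of $(r_p,p)$. Since $r_pP\equiv O\pmod{p^T}$, the
corresponding points of $\cZ$ satisfy~\eqref{eq:class}. To count the
classes, subtract from $(s,\xi)$ the vector $k(r_p,p)$, where
$k=\lfloor s/r_p\rfloor\le4M$. By~\eqref{eq:hasse}, the result
$(s',\xi')$ satisfies
$$
0\le s'<N,\qquad
|\xi'-ds'|\le 2Mx^{1/2}+4M|p-dr_p|\le14Mx^{1/2}.
$$
So there are at most $29MW$ classes, and $29MW\le KL/(6T)$
by~\eqref{eq:KL}.

We may therefore apply Lemma~\ref{lem:det} with $\cW$ equal to the
set of all places above the primes of $\cP_{d,N}$. The weights
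$\theta_w$ above each prime add up to $1$. Using~\eqref{eq:KL},
\eqref{eq:h1h2} and $N^2\ll T\log x$, we find that
$$
T\,\#\cP_{d,N}\log x\ll LN^2+K\log x\ll W^{1/2}\,T\log x.
$$
This proves~\eqref{eq:goal}. Summing over $d$, and then over the
powers of two $N>x^{5/6}$, we get
$$
\sum_N\sum_{d\le4x/N}\#\cP_{d,N}\ll\sum_N x^{5/4}N^{-1/2}
\ll x^{5/4-5/12}=x^{5/6}.
$$
The first assertion of the theorem follows.

Finally, let $y$ be large and put $x=Cy^3/2$. By the first assertion
and the prime number theorem, the sum of $\log p$ over the good
primes $p\le x$ outside $\cS$ is $(1+o(1))x$. On the other hand,
$$
\sum_{p\,:\,r_p\le y}\log p\le\sum_{n\le y}\log D_n\ll y^3.
$$
If $C$ is large enough, there is thus a good prime $p\le x$ outside
$\cS$ with $r_p>y$. The index $n=r_p$ is at most $2x=Cy^3$, and $D_n$
has a primitive divisor other than $p$.
\qed

\section{Proof of Theorem~\ref{thm:each}}
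\label{sec:proof2}

We show that every sufficiently large prime $p$ satisfies
\begin{equation}
\label{eq:depth}
e_p\log p\ll r_p^2\,\frac{\log(2d_p)}{\log p}.
\end{equation}
Write $n=r_p$, $\eta=\log(2d_p)$ and $T=e_p-1$. Let
$0<\varepsilon\le\min(\varepsilon_0,1/2)$ be a small constant. If
$\eta>\varepsilon\log p$, then~\eqref{eq:depth} follows
from~\eqref{eq:trivial}. So we assume that
$\eta\le\varepsilon\log p$, which implies $n\ge p^{1/2}$. In treating
this case, the implied constants do not depend on $\varepsilon$. We
may also assume that $T\ge1$, since otherwise~\eqref{eq:depth} is
clear.

As $E$ has no complex multiplication, we have $ab\ne0$. Let
$\Bbbk_0$, $Q$ and $j$ be as in Lemma~\ref{lem:aux}.

For $k\ge1$, the formal logarithm identifies the points of $E(\Q_p)$
congruent to $O$ modulo $p^k$ with the group $p^k\Z_p$. Now
$nP\equiv O\pmod{p^{T+1}}$, and $v_p(n)\le1$ by~\eqref{eq:hasse}.
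Hence $nP=nP'$ for some $P'\in E(\Q_p)$ with $P'\equiv O\pmod{p^T}$.
The point $U=P-P'$ lies in $E[n]$, and
\begin{equation}
\label{eq:U}
P\equiv U\pmod{p^T},\qquad Q\equiv jU\pmod p.
\end{equation}

We fix an integer $M>24c_0$ and set
$$
L=\bigl\lceil(6Tn^2\eta)^{1/2}\bigr\rceil,\qquad
K=\bigl\lceil(6Tn^2/\eta)^{1/2}\bigr\rceil.
$$
Then $6Tn^2\le KL\le24Tn^2$. We claim that
\begin{equation}
\label{eq:claim}
T\log p\ll L+K\eta.
\end{equation}
The right side is $O((Tn^2\eta)^{1/2})$ and $e_p\le2T$,
so~\eqref{eq:claim} implies~\eqref{eq:depth}.

Let $R$ be a torsion point of prime order $\ell>2p$, and let
$\Bbbk=\Bbbk_0(R,E[n])$. In $G=E\times E$ we take
$$
\Sigma=\{(R+sP+V,\ R+sQ+jV)\ :\ 0\le s<M,\ V\in E[n]\},
$$
a set of $Mn^2$ points. The points of $\Sigma+\Sigma$ are
\begin{equation}
\label{eq:points}
(2R+sP+V,\ 2R+sQ+jV),\qquad 0\le s\le2M-2,\quad V\in E[n].
\end{equation}
Let $\cW$ be the set of places of $\Bbbk$ extending the place of
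$\Bbbk_0$ given by $\Bbbk_0\subset\Q_p$. Then
$$
\sum_{w\in\cW}\theta_w=\frac1{[\Bbbk_0:\Q]}\ge\frac14.
$$

Let $w\in\cW$ and put $V'=sU+V\in E[n]$. By~\eqref{eq:U}, the two
components of~\eqref{eq:points} are congruent to $2R+V'$ modulo $p^T$
and to $2R+jV'$ modulo $p$, respectively. Neither reduces to $O$,
because $2nR$ has order $\ell\ne p$. So the set $\cZ$ of coordinates
of $\Sigma+\Sigma$ lies in ${\mathcal O}_w^2$. Sorted according to
$V'$, it falls into at most $n^2\le KL/(6T)$ classes
satisfying~\eqref{eq:class}. By~\eqref{eq:height} we may take
$h_1\ll1$ and $h_2\ll\eta$. If the nonvanishing hypothesis of
Lemma~\ref{lem:det} holds, that lemma gives~\eqref{eq:claim}.

Suppose that it does not hold. Then Lemma~\ref{lem:zero} provides a
subgroup $H$ satisfying~\eqref{eq:zero}. It is not trivial, since
$T\,\#\Sigma=MTn^2>c_0KL$. As $E$ has no complex multiplication, $H$
is the kernel of a map
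$$
(Z_1,Z_2)\longmapsto\lambda Z_1+\mu Z_2
$$
with coprime integers $\lambda$ and $\mu$. It is parametrized by
$Z\mapsto(\mu Z,-\lambda Z)$, so $\delta(H)=L\mu^2+K\lambda^2$. Put
$$
m=n/\gcd(n,\lambda+\mu j).
$$
We have $(\lambda+\mu j)E[n]=E[m]$, and $\lambda P+\mu Q$ has infinite
order. Therefore
$$
\#\bigl((\Sigma+H)/H\bigr)=Mm^2.
$$

If $\mu=0$, then $H=\{O\}\times E$ and $m=n$, and~\eqref{eq:zero}
reads $Mn^2\le c_0L$. Together with~\eqref{eq:trivial}, this gives
$$
n^2\ll T\eta\le\varepsilon T\log p\ll\varepsilon n^2,
$$
which is impossible if $\varepsilon$ is small enough. Hence
$\mu\ne0$ and $\rho(H)=1$, and~\eqref{eq:zero} yields
\begin{equation}
\label{eq:small}
m^2\lambda^2\ll L/T\qquad\text{and}\qquad m^2\mu^2\ll K/T.
\end{equation}
The point $Z=m(\lambda P+\mu Q)\in E(\Bbbk_0)$ is not $O$. It is
congruent to $O$ modulo $p$, because $Q\equiv jP\pmod p$ and
$n\mid m(\lambda+\mu j)$. Thus $|X(Z)|_p\ge p^2$, and
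$h(X(Z))\ge\frac12\log p$. From~\eqref{eq:height}
and~\eqref{eq:small} we obtain
$$
\log p\ll\hat h(Z)\ll m^2\lambda^2+m^2\mu^2\eta\ll\frac{L+K\eta}{T}.
$$
This is~\eqref{eq:claim} again, and~\eqref{eq:depth} is proved.

Now let $n$ be any sufficiently large index. Every prime
$p\mid\Phi_n$ is then good, and~\eqref{eq:hasse} shows that
$p\ge n/2$ and $2d_p\le4P^+(\Phi_n)/n$. Lemma~\ref{lem:prim}
and~\eqref{eq:depth} give
$$
n^2\ll\sum_{p\mid\Phi_n}e_p\log p
\ll\omega(\Phi_n)\,n^2\,\frac{\log\left(4P^+(\Phi_n)/n\right)}{\log n},
$$
which is the stated inequality. For a large solitary prime $p$ it
becomes $\log(4p/r_p)\gg\log r_p$, so that $r_p\le p^{1-c}$ for some
constant $c>0$.
\qed

\end{document}
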